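\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\sS}{\mathsf S}
\newcommand{\sR}{\mathsf R}
\newcommand{\nn}[1]{[\![#1]\!]}
\DeclareMathOperator{\dive}{div}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{remark}{Remark}
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}

\begin{document}
\title[MHD around Couette flow with a transverse field]{Sobolev Stability Threshold Zero for the 2D MHD Equations Around Couette Flow with a Transverse Magnetic Field}
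\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the 2d MHD equations on $\T\times\R$ with equal viscosity and resistivity $\mu\in[0,1]$. The data are close to Couette flow and a constant magnetic field with nonzero vertical component. We prove global stability, inviscid damping and enhanced dissipation for $H^{13}$ perturbations whose size does not depend on $\mu$. This lowers the threshold for such fields from $1/3^+$ to $0$ and includes the ideal equations. Since the shear stretches the field, the reference solution depends on time and the $L^2$ estimates carry a factor $\langle t\rangle$. We show that this factor cannot be removed.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
The size of the disturbances that a shear flow is known to absorb usually shrinks with the dissipation. This article shows that no such shrinking occurs in a conducting fluid whose magnetic field crosses the streamlines. We consider a velocity $V$ and a magnetic field $B$ solving
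\begin{align}\tag{MHD}\label{MHD}\begin{split}
\p_tV+(V\cdot\nabla)V+\nabla P&=\nu\Delta V+(B\cdot\nabla)B,\\
\p_tB+(V\cdot\nabla)B&=\kappa\Delta B+(B\cdot\nabla)V,\\
\dive V=\dive B&=0,
\end{split}\end{align}
for $(t,X,Y)\in\R_+\times\T\times\R$. The data are close to the Couette flow $V_s=Ye_1$ and a constant field $\alpha\in\R^2$. With $\mu=\min(\nu,\kappa)$, the \emph{stability threshold} is the least $\lambda\ge0$ such that Sobolev perturbations of size $\delta\mu^\lambda$ are stable, cf.\ \cite{BGM}. One writes $\lambda^+$ if a logarithm is lost.

The MHD part of Knobel's theorem \cite[Theorem 1]{K} gives the threshold $1/3^+$ in $H^N$, $N\ge13$, and it includes fields with $\alpha_2\neq0$. That case needs a correction. Since $(\alpha\cdot\nabla)V_s=\alpha_2e_1$, the pair $(V_s,\alpha)$ is not stationary. The solution of \eqref{MHD} with these data is
\[
V_s=Ye_1,\qquad B_s(t)=(\alpha_1+\alpha_2t,\ \alpha_2).
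\]
The perturbation system of \cite{K} is the one obtained when $\alpha_2e_1$ is cancelled by an external source. We treat \eqref{MHD} itself, for the same class of initial data and $\nu=\kappa$. We obtain the following improvements:
\begin{itemize}
\item the threshold is lowered from $1/3^+$ to $0$, the least possible value, with no logarithmic loss;
\item the ideal equations are included, globally in time and in an unweighted Sobolev space.
\end{itemize}
We write $z=(v,b)=(V-V_s,B-B_s)$, and $z^x$, $z^y$ for the horizontal and vertical components. The average in $X$ is $z_=$, and $z_{\neq}=z-z_=$.

\begin{theorem}[Threshold for transverse fields]\label{thm:thres}
Let $\alpha_2\ne0$. There are $\delta_\alpha,c,C>0$, depending only on $\alpha$, with the following property. Let $\nu=\kappa=\mu\in[0,1]$ and $N\ge13$. Let $(V_{in}-Ye_1,B_{in}-\alpha)\in H^N$ be divergence free with
\[
\|V_{in}-Ye_1,\ B_{in}-\alpha\|_{H^{13}}=\eps\le\delta_\alpha .
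\]
Then \eqref{MHD} has a unique global solution with $z\in C_tH^N$, and the following holds for all $t\geq0$.

\noindent\textbf{Stability:}
\begin{equation}\label{eq:A}
\|(B\cdot\nabla)z\|_{L^\infty}+\langle t\rangle^{-3/4}\|z\|_{L^\infty}+\langle t\rangle^{-1}\|z\|_{L^2}\le C\eps .
\end{equation}
\textbf{Inviscid damping:}
\begin{equation}\label{eq:B}
\langle t\rangle\|(B\cdot\nabla)z^y\|_{L^\infty}+\langle t\rangle^{1/4}\|z^y\|_{L^\infty}\le C\eps .
\end{equation}
\textbf{Enhanced dissipation:}
\begin{equation}\label{eq:C}
\|z^x_{\neq}\|_{L^2}+\langle t\rangle\|z^y\|_{L^2}\le C\eps\langle t\rangle e^{-c\mu^{1/3}t}.
\end{equation}
If $\mu>0$, then also $\|z(t)\|_{L^2}\to0$ as $t\to\infty$.
\end{theorem}

In particular $\|z\|_{L^\infty}/|B_s|\to0$ uniformly in $\mu$. The estimate stated in \cite{K} is \eqref{eq:C} without the factor $\langle t\rangle$ on the right. For \eqref{MHD} this factor is necessary, however small the data are.

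\begin{prop}[Sharpness]\label{pro:sharp}
Let $\alpha_2\neq0$. There are $c_\alpha,\tau_\alpha>0$ such that for all $\mu\in[0,1]$ and $\tau\ge\tau_\alpha$ with $\mu\tau^3\le1$, there are data with arbitrarily small $\eps>0$ for which
\[
\|b^x_{\neq}(\tau)\|_{L^2}\ge c_\alpha\eps\tau,\qquad \|b^y(\tau)\|_{L^2}\ge c_\alpha\eps .
\]
\end{prop}

\begin{remark}
We do not treat $\nu\neq\kappa$ or $\alpha_2=0$. The equality $\nu=\kappa$ is essential for the maximum principle in Subsection \ref{sec:max}. The exponents $3/4$ and $1/4$ are not optimized.
\end{remark}

\subsection{Approach and Main Result}
After replacing $B$ by $-B$ if necessary and shifting time by $\alpha_1/\alpha_2$, we have
\[
B_s=a(t,1),\qquad a=|\alpha_2| .
\]
This normalization is in force everywhere except in Section \ref{sec:lin}. The proof has three steps.

\medskip\noindent\textbf{Step 1: Magnetic coordinates.}
Write $v=\nabla^\perp\psi$ and $b=\nabla^\perp\phi$. For large $t$ we use the coordinates
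\begin{equation}\label{eq:coord}
y=Y-\frac{\phi}{at},\qquad x=X-ty,
\end{equation}
in which the field lines are $\{x=\text{const}\}$. Put $\p_y^t=\p_y-t\p_x$ and $\nabla_t=(\p_x,\p_y^t)$. The adapted unknowns are
\[
w=(u,\beta)=(\nabla_t^\perp\psi,\nabla_t^\perp\phi),\qquad q=\frac{w}{at}.
\]
They solve a quasilinear system whose coefficients are functions of $q$. The growth of $B_s$ thus gains a factor $1/t$ in the nonlinearity.

\medskip\noindent\textbf{Step 2: Energy estimates.}
We allow a large loss across the field lines and use
\[
\Gamma=(t^{-3}\p_x,\p_y),\qquad \Gamma^{ij}=(t^{-3}\p_x)^i\p_y^j,\qquad \|f\|_{(n)}^2=\sum_{i+j\le n}\|\Gamma^{ij}f\|_{L^2}^2 .
\]
The critical times of the Orr mechanism matter only for $\p_y^{13}w$. There we separate the two families of Alfv\'en waves by a nonlocal symmetrizer and remove their coupling by a normal form.

\medskip\noindent\textbf{Step 3: Pointwise estimates.}
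The energy estimate requires a bound on $\|\p_yw\|_{L^\infty}$ with no loss in time. We obtain it from a maximum principle for the derivatives of the Els\"asser variables along $B$.

\medskip
These steps give the following theorem, from which Theorem \ref{thm:thres} is deduced. Define
\[
\cK(t)=t^{-3/4}\|w\|_{L^\infty}+\|\Gamma w\|_{L^\infty}+\mu\|\nabla_t^2w\|_{L^\infty}+\|\nabla_tP\|_{L^\infty}.
\]

\begin{theorem}\label{thm:main}
There are $t_0,\delta_\alpha>0$, depending only on $\alpha$, such that for $\mu\in[0,1]$ and divergence free Schwartz perturbations with $\eps\le\delta_\alpha$ the solution is global. For $t\ge t_0$ the coordinates \eqref{eq:coord} are defined, and
\[
\cK(t)+t\|\p_yw^y\|_{L^\infty}\lesssim\eps,\qquad \|w\|_{(13)}+\|\p_xw\|_{L^2}\lesssim\eps t^{21/20}.
\]
\end{theorem}

\subsection{Literature Overview}
For the Euler equations, Couette flow is stable in Gevrey classes \cite{BM}, and echoes cause instability at lower regularity \cite{DM}. For the Navier--Stokes equations, Sobolev stability at size $\nu^{1/3}$ is proved in \cite{MZ,WZ}.

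For the 2d MHD equations with a horizontal field, thresholds were obtained in \cite{Dolce,Knr,WaZh} and improved to $1/3^+$ in \cite{K}. Wu, Yu and Zhu \cite{WYZ} removed the logarithm for $|\alpha_1|\ge(\nu+\kappa)/(3\sqrt{\nu\kappa})$. Vertical dissipation is treated in \cite{LWZ}. In Gevrey classes, the inviscid resistive system is studied in \cite{ZZ}, and the ideal system up to times $\eps^{-1}$ in \cite{Kid}. To our knowledge \cite{K} is the only earlier threshold result for $\alpha_2\neq0$. Sheared fields such as $B_s$, and the plane waves on them, are classical in the physics literature \cite{Craik,BH}. Without shear, global stability of a constant field in ideal MHD is known for localized data \cite{BSS}.

Several of our tools have precedents. The magnetic potential is used as a coordinate for MHD boundary layers by Liu, Xie and Yang \cite[Section 5]{LXY}. The bilinear form in Subsection \ref{sec:top} is the wave momentum of the displacement formulation of MHD \cite{FR}, and the normal form there follows the idea of the adiabatic theorem \cite{Kato}. In Section \ref{sec:thres} we use a variant of the adapted velocity of \cite{K,Kid} and a multiplier of the type used in \cite{DWZ}.

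\subsection{Structure of the Article}
Section \ref{sec:lin} discusses the linear dynamics and proves Proposition \ref{pro:sharp}. Section \ref{sec:coord} derives the equations in magnetic coordinates and introduces a class of operators. Theorem \ref{thm:main} is proved in Section \ref{sec:main}, and Theorem \ref{thm:thres} in Section \ref{sec:thres}.

\subsection{Notations and Conventions}
From now on $N=13$. We write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the norm and scalar product of $L^2$, and $\|\cdot\|_\infty$ for the $L^\infty$ norm. We set $h^\perp=(-h^y,h^x)$ and $\langle t\rangle=(1+t^2)^{1/2}$. The operators $\nabla,\Delta$ refer to $(X,Y)$, while $\dive_t,\Delta_t$ are formed with $\nabla_t$. The Fourier variables of $(x,y)$ are $(k,\eta)$, and $\Lambda^2=k^2+(\eta-kt)^2$. The symbol $f(q)$ stands for a smooth tensor valued function of $q$ near $0$, and $f_0(q)$ for one that vanishes at $0$. Implicit constants never depend on $\mu$, $\eps$ or $t$.

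We use the Moser inequalities for products and compositions in $\|\cdot\|_{(n)}$, and
\begin{align}
\|[\Gamma^{ij},f]h\|&\lesssim\|\Gamma f\|_\infty\|h\|_{(n-1)}+\|\Gamma f\|_{(n-1)}\|h\|_\infty,&& i+j\le n,\label{eq:moser}\\
\|\Gamma^if\|_\infty&\lesssim t^{3/2}\|f\|^{1-\frac{i+1}n}\|f\|_{(n)}^{\frac{i+1}n},&& i\le n-2,\label{eq:GN1}\\
\|\Gamma^if\|_\infty&\lesssim\|f\|_\infty^{1-\frac i{n-1}}\big(t^{3/2}\|f\|_{(n)}\big)^{\frac i{n-1}},&& i\le n-2.\label{eq:GN2}
\end{align}
Here $\Gamma^i$ is any product of $i$ components of $\Gamma$. These are the usual commutator and Gagliardo--Nirenberg inequalities in the variables $(t^3x,y)$. Their constants are uniform for $t\ge1$.

\section{Linear Dynamics and Heuristics}\label{sec:lin}
In the frame $(X-tY,Y)$ the operator $B_s\cdot\nabla$ has the constant symbol $i\Omega$, where $\Omega=\alpha_1k+\alpha_2\eta$. The linearized equations are
\[
\p_t\hat\phi=i\Omega\hat\psi-\mu\Lambda^2\hat\phi,\qquad \p_t(\Lambda^2\hat\psi)=i\Omega\Lambda^2\hat\phi-\mu\Lambda^4\hat\psi .
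\]
The following picture motivates the proof but is not used in it. At a large critical time $t=\eta/k$, the Alfv\'en frequency $|\Omega|$ is of size $|k|t$. The modes that could produce echoes therefore oscillate very fast. Modes with $\Omega\approx0$ do not oscillate, and their field is stretched. They make the Alfv\'en speed vary from one field line to the next. For this reason we only ask for uniform bounds on derivatives along the field lines.

\begin{proof}[Proof of Proposition \ref{pro:sharp}]
At $k=1$, $\eta_*=-\alpha_1/\alpha_2$ we have $\Omega=0$, so
\[
\hat\phi(\tau)=\hat\phi(0)\exp\Big(-\mu\int_0^\tau\Lambda^2\,dt\Big).
\]
If $\tau\ge1+2|\eta_*|$ and $\mu\tau^3\le1$, the exponential is bounded below and $|\eta_*-\tau|\ge\tau/2$. Take $v_{in}=0$, and let $\hat\phi_{in}$ be smooth and supported sufficiently close to $\pm(1,\eta_*)$. Since $|\hat b^x|=|\eta-kt||\hat\phi|$ and $|\hat b^y|=|k\hat\phi|$, continuity in $\eta$ gives both lower bounds for the linear solution. Now multiply the data by a small number. On $[0,\tau]$ the nonlinear solution differs from the linear one by $O_\tau(\eps^2)$ in $L^2$.
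\end{proof}

\section{Construction of Coordinates and Operators}\label{sec:coord}
The standard energy method gives local well-posedness for $z$, together with
\begin{equation}\label{eq:local}
\tfrac{d}{dt}\|z\|_{H^n}\le C_n(1+\|\nabla z\|_\infty)\|z\|_{H^n},\qquad n\ge3,
\end{equation}
uniformly in $\mu$. Until the end of Section \ref{sec:thres} we take Schwartz data. Rapid decay in $Y$ is propagated, since for each horizontal mode the symbol of the Leray projection is smooth. This justifies all integrations by parts and maximum principles below. No estimate will depend on $\|\phi\|_\infty$.

\subsection{The Equations in Magnetic Coordinates}
Let $\Phi=a(X-tY)+\phi$, so that $B=\nabla^\perp\Phi$. We fix the additive constant in $\phi(t)$ by requiring
\begin{equation}\label{eq:Phi}
(\p_t+V\cdot\nabla-\mu\Delta)\Phi=0 .
\end{equation}
If $\|b^x\|_\infty<at/2$, then \eqref{eq:coord} is a diffeomorphism of $\T\times\R$, and $x=\Phi/a$. Its inverse is $X=x+ty$, $Y=y+g$, where $g=\phi/(at)$. Define
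\begin{gather*}
J=1+\p_y^tg=1-\frac{\beta^x}{at},\qquad F=\begin{pmatrix}1&0\\ \p_xg&J\end{pmatrix},\qquad M=\frac{F^TF}J,\qquad e=\begin{pmatrix}J\\-\p_xg\end{pmatrix},\\
\sigma=\frac{u^x}{atJ},\qquad\rho=J^{-2}-\sigma^2 .
\end{gather*}
Since $\p_xg=\beta^y/(at)$, these are all smooth functions of $q$. We also set
\[
d=\frac gt,\qquad T=\p_t+d\,\p_y,\qquad Lh=h^ye+\frac{h^x\beta}{at^2},\qquad\tilde\Delta=(F^TF)^{-1}:\nabla_t^2 .
\]
The chain rule gives $\nabla_t=F^T\nabla$, $dX\,dY=J\,dx\,dy$, and
\begin{equation}\label{eq:dict}
v=\frac{Fu}J=\Big(\frac{u^x}J,\,u^y+\sigma\beta^y\Big),\quad b=\frac\beta J,\quad B=\frac aJ(t,1+\p_yg),\quad B\cdot\nabla=\frac aJ\p_y .
\end{equation}
Using $[\p_t,\p_y^t]=-\p_x$ and $\p_y=t\p_x+\p_y^t$, we find for scalar $f$ that
\begin{equation}\label{eq:Tcomm}
T\nabla_t^\perp f=\nabla_t^\perp Tf+L\nabla^\perp_tf,\qquad T\nabla_tf=\nabla_tTf-\p_xf\,(e_2+\nabla_tg)-t^{-1}\p_y^tf\,\nabla_tg .
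\end{equation}

\begin{lemma}\label{lem:sys}
The unknowns satisfy $\dive_tu=\dive_t\beta=0$ and
\begin{align}\label{eq:sys}\begin{split}
Tu+2a\sigma\p_yu-a\rho\,\p_y\beta+(u^y+2\sigma\beta^y)e-\frac{\sigma J}t\beta+M^{-1}\nabla_tP&=\mu\nabla_t^\perp\tilde\Delta\psi,\\
T\beta-a\p_yu-L\beta&=\mu\nabla_t^\perp\tilde\Delta\phi .
\end{split}\end{align}
The right-hand side has the form $\mu\Delta_tw+\mu\dive_t(f_0(q)\nabla_tw)+\mu f(q)\nabla_tq\,\nabla_tw$.
\end{lemma}

\begin{proof}
At a given instant, the time derivatives of $\psi,\phi$ in the new coordinates are affine functions of the Eulerian ones, and $P$ does not depend on $\mu$. We may therefore compute the ideal and the dissipative contributions separately.

Let $\mu=0$. Then $x$ is transported by $V$. From $X=x+ty$, the material derivative of $y$ is $(V^x-y)/t=d+a\sigma$. Hence the material derivative is $T+a\sigma\p_y$, and \eqref{eq:Phi} becomes
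\[
T\phi=a(tv^y-v^x)-a\sigma(t\beta^y-\beta^x)=a(tu^y-u^x)=a\p_y\psi .
\]
With \eqref{eq:Tcomm} this is the second equation. The momentum equation reads
\[
(T+a\sigma\p_y)v+v^ye_1-\tfrac aJ\p_yb+F^{-T}\nabla_tP=0 .
\]
Differentiating \eqref{eq:dict} gives, for $\p\in\{T,\p_y\}$,
\[
\p v=J^{-1}F\big(\p u+\sigma t\,\p(\beta/t)\big),\qquad\p_yb=J^{-2}F\p_y\beta .
\]
Multiply the momentum equation by $JF^{-1}$, which maps $e_1$ to $e$, and insert $T\beta=a\p_yu+L\beta$. This gives the first equation.

The dissipation adds $\mu\Delta f$ to the Eulerian time derivative of $f\in\{\psi,\phi\}$. At fixed $X$ it adds $-\mu\Delta\phi/(at)=\mu\Delta y$ to that of $y$. Its contribution to $Tf$ is therefore $\mu(\Delta f-\Delta y\,\p_y^tf)=\mu\tilde\Delta f$. The last claim follows from the product rule.
\end{proof}

\subsection{Bootstrap Assumption}
We will choose $\delta>0$ small, then $t_0\ge1/\delta$ large and later than the initial time, and finally $\eps$ small. Until Theorem \ref{thm:main} is proved, implicit constants depend only on $a$.

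Let $Z^\pm=V\pm B$ and $z^\pm=v\pm b$, and put
\begin{equation}\label{eq:G}
G^\pm=(B\cdot\nabla)Z^{\pm,x}-a=b^y+\tfrac aJ\p_yz^{\pm,x}.
\end{equation}
By \eqref{eq:local}, for small $\eps$ the solution exists up to time $2t_0$, and
\begin{equation}\label{eq:init}
t^{1/5}\cK(t)+\|w\|_{(N)}+\|\p_xw\|+\|G^\pm\|_\infty\le\eps_0:=C(t_0,\alpha)\eps\qquad\text{on }[t_0,2t_0].
\end{equation}
We take $\eps_0\le\delta$ and work on an interval $[t_0,t^*]$, $t^*\ge2t_0$, where the following holds.

\smallskip\noindent\textbf{Bootstrap assumption:}
\begin{equation}\label{eq:boot}
\cK(t)\le\delta .
\end{equation}
We write $\omega=\eps_0+\sup_{[t_0,t^*]}\cK\le2\delta$.

If $h\in L^2$ and $\dive_th=0$, then $h^y$ has zero mean in $x$ and $t\p_xh^y=\p_xh^x+\p_yh^y$. Thus
\begin{equation}\label{eq:damp}
t\|h^y\|\le\|h^x\|+\|\p_x^{-1}\p_yh^y\|,\qquad t\|h^y\|_\infty\lesssim\|h^x\|_\infty+\|\p_yh^y\|_\infty .
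\end{equation}
We have $\p_xd=\beta^y/(at^2)$, $\p_yd=(t\beta^y-\beta^x)/(at^2)$ and $\|\nabla_tw\|_\infty^2\lesssim\|w\|_\infty\|\nabla_t^2w\|_\infty$. Together with \eqref{eq:damp}, and \eqref{eq:sys} for $Tq$, this gives
\begin{align}\label{eq:coef}\begin{aligned}
\|q\|_\infty+\|w^y\|_\infty&\lesssim\omega t^{-1/4},&\|\p_xg\|_\infty+\|\p_xd\|_\infty+\|\p_yd\|_\infty&\lesssim\omega t^{-5/4},\\
\|\Gamma q\|_\infty+\|Tq\|_\infty&\lesssim\omega t^{-1},&\mu\|\nabla_tq\|_\infty^2&\lesssim\omega^2t^{-5/4}.
\end{aligned}\end{align}

Let $\PP$ be the orthogonal projection onto $\dive_t$-free fields and $\QQ=1-\PP$. The field $Tu-Lu$ is $\dive_t$-free by \eqref{eq:Tcomm}. Hence \eqref{eq:sys} implies
\begin{align}\label{eq:press}\begin{split}
&\dive_t(M^{-1}\nabla_tP+r)=0,\\
&r=Lu+2a\sigma\p_yu-a(\rho-1)\p_y\beta+(u^y+2\sigma\beta^y)e-\sigma J\beta/t .
\end{split}\end{align}
So $\nabla_tP=\QQ[(1-M^{-1})\nabla_tP-r]$. The Moser inequalities and \eqref{eq:boot} give, for small $\delta$,
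\begin{equation}\label{eq:pressN}
\|\nabla_tP\|_{(N-1)}\lesssim\|w\|_{(N)} .
\end{equation}

Errors are measured by
\[
\|h\|_D^2=t^{-1}\|h\|^2+\mu\|\nabla_th\|^2,\qquad \cD^2=t^{-1}\|w\|_{(N)}^2+\mu\|\nabla_tw\|_{(N)}^2,
\]
and by the dual norm $\|\cdot\|_{D^*}$. Note that $\|h_0+\mu\dive_th_1\|_{D^*}\le t^{1/2}\|h_0\|+\mu^{1/2}\|h_1\|$.

\subsection{A Class of Operators}
Let $L_0h=Jh^ye_1$, and define the symmetric operators
\[
\cM_0=1+\PP(M-1)\PP,\qquad\cM_1=\PP\sigma M\PP,\qquad\cM_2=\PP\rho M\PP .
\]
Let $\mathfrak A$ consist of the finite sums of products of $\PP$, $\cM_0^{-1}$ and multiplications by matrices $f(q)$. Let $\mathfrak I\subset\mathfrak A$ consist of the sums in which each product contains a factor $(e_2\otimes e_2)\PP$ or $\PP(e_2\otimes e_2)$. We use the same names for matrices with such entries.

For $\cA\in\mathfrak A$, let $\cA_\circ$ be the Fourier multiplier obtained by setting $q=0$. Define $\cA'$ by the Leibniz rule and
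\[
f(q)'=0,\qquad\PP'=\QQ L_0\PP+\PP L_0^T\QQ,\qquad(\cM_0^{-1})'=-\cM_0^{-1}\cM_0'\cM_0^{-1}.
\]
Then $\cA'\in\mathfrak I$. Only finitely many elements of $\mathfrak A$ will be used.

\begin{lemma}\label{lem:op}
Let $\cA\in\mathfrak A$.
\begin{itemize}
\item[(i)] We have $(\cA')_\circ=\p_t\cA_\circ$. In the operator norm of $L^2$,
\begin{gather*}
\|\cA\|\lesssim1,\qquad\|\cA-\cA_\circ\|\lesssim\delta t^{-1/4},\qquad\mu^{1/2}\|[\nabla_t,\cA]\|\lesssim\delta t^{-1/2},\\
\|[\p_y,\cA]\|+\|[T,\cA]-\cA'\|\lesssim\delta t^{-1}.
\end{gather*}
Consequently $\cA$ is bounded on $D$ and $D^*$, and $\cA-\cA_\circ$ has norm $O(\delta)$ on both.
\item[(ii)] If $\cA\in\mathfrak I$, then
\[
\|\cA h\|\lesssim t^{-1}\|\langle\p_y\rangle h\|,\qquad\|(\cA-\cA_\circ)h\|\lesssim\delta t^{-1}\|\langle\p_y\rangle h\| .
\]
\end{itemize}
\end{lemma}

\begin{proof}
For $f(q)$, (i) follows from \eqref{eq:coef}. The projection $\PP$ commutes with $\p_y$ and $\nabla_t$. By \eqref{eq:Tcomm} and \eqref{eq:coef},
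\begin{equation}\label{eq:PTQ}
\QQ T\PP=\QQ L_0\PP+O(\delta/t),\qquad\PP T\QQ=-\PP L_0^T\QQ+O(\delta/t),
\end{equation}
and the errors vanish if $q=0$. Since $[T,\PP]=\QQ T\PP-\PP T\QQ$, (i) holds for $\PP$. It passes to products and to $\cM_0^{-1}$.

For (ii), the symbol of $(e_2\otimes e_2)\PP$ vanishes for $k=0$. For $k\ne0$ it has size $|k|/\Lambda\le(1+|\eta|)/t$, because $|k|t\le\Lambda+|\eta|$. By (i), every other factor is bounded in the norms $\|h\|$ and $\|\langle\p_y\rangle h\|$. Its difference from its value at $q=0$ is $O(\delta)$ in both. Telescoping the product gives the claim.
\end{proof}

\section{Proof of the Main Theorem}\label{sec:main}
Theorem \ref{thm:main} follows from two propositions, in which \eqref{eq:boot} is assumed and $\delta$ is small.

\begin{prop}\label{pro:energy}
On $[t_0,t^*]$ we have $\|w\|_{(N)}+\|\p_xw\|\lesssim\eps_0t^{21/20}$.
\end{prop}

\begin{prop}\label{pro:point}
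On $[t_0,t^*]$ we have $\cK\lesssim\eps_0+\omega t_0^{-1/20}$ and $\|\p_yw^y\|_\infty\lesssim\omega/t$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:main}]
For large $t_0$, Proposition \ref{pro:point} gives $\omega\lesssim\eps_0$. For small $\eps$ this improves \eqref{eq:boot} to $\cK\le\delta/2$. Under \eqref{eq:boot} we have $\|b\|_\infty\lesssim\delta t^{3/4}$ and $\|\nabla z\|_\infty\lesssim\delta t^4$. So the coordinates remain valid, and the solution continues by \eqref{eq:local}. By continuity $t^*$ can be taken arbitrarily large.
\end{proof}

\subsection{The Differentiated System}
\begin{lemma}\label{lem:diff}
Let $W=(U,H)=\Gamma^{ij}w$ with $i+j\le N$. Then $U,H$ are $\dive_t$-free, and
\begin{align}\label{eq:W}\begin{split}
TU+2a\sigma\p_yU-a\rho\,\p_yH+J(U^y+2\sigma H^y)e_1+M^{-1}\nabla_t\Pi&=\mu\Delta_tU-\tfrac{3i}tU+R_1,\\
TH-a\p_yU-JH^ye_1&=\mu\Delta_tH-\tfrac{3i}tH+R_2,
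\end{split}\end{align}
with $\Pi=\Gamma^{ij}P$ and $\|R\|_{D^*}\lesssim\delta\cD$. The difference $W_s=w(x+s,y)-w(x,y)$ satisfies \eqref{eq:W} with $i=0$, the corresponding difference $\Pi$ of $P$, and $\|R\|_{D^*}\lesssim\delta\|W_s\|_D$.
\end{lemma}

\begin{proof}
The commutators come from $d\,\p_yw$, $f(q)\p_yw$, $f(q)w^y$ and $M^{-1}\nabla_tP$. By \eqref{eq:boot} and \eqref{eq:coef}, the factors $\p_yw$, $w^y$, $\nabla_tP$ are $O(\delta)$, and $\Gamma d$, $\Gamma q$ are $O(\delta/t)$. Also $\|\Gamma d\|_{(N-1)}+\|q\|_{(N)}\lesssim t^{-1}\|w\|_{(N)}$. By \eqref{eq:moser} and \eqref{eq:pressN}, all commutators are $O(\delta t^{-1}\|w\|_{(N)})$ in $L^2$. The same bound holds for derivatives of the terms $f_0(q)w/t$, and for the error made in replacing $e$ by $Je_1$.

For the dissipative terms,
\begin{align*}
\|f_0(q)\nabla_tw\|_{(N)}&\lesssim\delta\|\nabla_tw\|_{(N)}+\|\nabla_tq\|_\infty\|w\|_{(N)},\\
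\|f(q)\nabla_tq\nabla_tw\|_{(N)}&\lesssim\|\nabla_tq\|_\infty\|\nabla_tw\|_{(N)}+\|\nabla_tq\|_\infty^2\|w\|_{(N)} .
\end{align*}
Since $\mu\|\nabla_tq\|_\infty^2\lesssim\delta^2/t$, they contribute $O(\delta\cD)$ in $D^*$.

For $W_s$, subtract \eqref{eq:sys} from its translate. Differences of functions of $q$ are $O(|W_s|/t)$ pointwise. The difference of $d$ has zero mean in $x$, so its $L^2$ norm is $O(t^{-2}\|W_s\|)$. The same $L^\infty$ bounds then give the claim.
\end{proof}

Define
\[
\cE[W]=\int U\cdot MU+\rho H\cdot MH=(1+O(\delta))\|W\|^2 .
\]
Test \eqref{eq:W} with $(MU,\rho MH)$. The pressure drops out. The first order terms are total derivatives in $y$, up to derivatives of the coefficients, which are $O(\delta/t)$. The term containing $3i/t$ has a good sign. Hence
\begin{equation}\label{eq:basic}
\tfrac12\tfrac d{dt}\cE[W]+\mu\|\nabla_tW\|^2\le(1+C\delta)\|W\|\|W^y\|+C\delta\cD^2 .
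\end{equation}
For $W=W_s$ the same holds with $\|W_s\|_D$ in place of $\cD$.

\subsection{Derivatives Along the Field}\label{sec:top}
For $W=\p_y^Nw$, the term $\|W^y\|$ in \eqref{eq:basic} gains no decay from \eqref{eq:damp}. We use a different energy.

\begin{lemma}\label{lem:top}
There is a functional $E_N=\|\p_y^Nw\|^2+O(\delta\|w\|_{(N)}^2)$ such that
\[
\tfrac d{dt}E_N+2\mu\|\nabla_t\p_y^Nw\|^2\lesssim\delta\cD^2 .
\]
\end{lemma}

\begin{proof}
In this proof all operators act on pairs of $\dive_t$-free fields. Let
\[
\sS=\begin{pmatrix}0&1\\1&0\end{pmatrix},\qquad\sR=\begin{pmatrix}-1&0\\0&1\end{pmatrix},\qquad(\Xi,\tilde\Xi)_\sS=\langle\sS\Xi,\tilde\Xi\rangle .
\]

\textbf{Canonical form.} For $W=(U,H)=\p_y^nw$, put
\[
p=M(U+\sigma H),\qquad m=\PP p,\qquad\Xi_n=\cC W:=(m,H).
\]
Then $\cC_\circ=1$ and $U=\cM_0^{-1}(m-\cM_1H)$. We claim that
\begin{equation}\label{eq:can}
\PP T\Xi_n=aA\p_y\Xi_n+\cO\Xi_n+\mu\Delta_t\Xi_n+O_{D^*}(\delta\cD),
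\end{equation}
where
\[
A(m,H)=(\cM_2H-\cM_1U,\ U),\qquad\cO(m,H)=\big(-\PP L_0^Tm+\PP(\sigma H^\perp),\ \PP L_0H\big).
\]
The second component is immediate from \eqref{eq:W}. For the first, we calculate modulo $O_{D^*}(\delta\cD)$. Since $M=\operatorname{diag}(1/J,J)+O(\delta/t)$, \eqref{eq:W} and Lemma \ref{lem:op}(i) give
\[
\PP Tp=a\p_y(\cM_2H-\cM_1U)-\PP\big((U^y+\sigma H^y)e_1\big)+\mu\Delta_tm .
\]
By \eqref{eq:PTQ},
\[
\PP Tm=\PP Tp+\PP L_0^T(p-m),\qquad L_0^Tp=(U^x+\sigma H^x)e_2 .
\]
The two explicit zero order terms add up to $\PP(U+\sigma H)^\perp$, and $\PP U^\perp=0$. This proves \eqref{eq:can}.

Observe that $\sS A$ is symmetric, $\sS\cO$ is antisymmetric, and $\cO\in\mathfrak I$. Moreover
\[
A_\circ=\sS,\qquad\cO_\circ=\theta\sR,\qquad\theta=\frac{k(kt-\eta)}{\Lambda^2},
\]
with $\theta=0$ for $k=0$. For $\cA=\PP\cA\PP\in\mathfrak A$, define
\[
\cA^\sharp=\PP\cA'\PP+[\cA,\cO]\in\mathfrak I .
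\]
This operation obeys the Leibniz rule. By Lemma \ref{lem:op}(i), two expressions for the same operator give the same $\cA^\sharp$ up to $O(\delta/t)$.

\textbf{Differentiation formulas.} The adjoint of $d\,\p_y$ is $-d\,\p_y+O(\delta/t)$. Also $\p_y\Xi_{n-1}=\Xi_n+O(\delta t^{-1}\|w\|_{(N)})$ in $L^2$. For $\cA\in\mathfrak I$ and $j\in\{1,2\}$, \eqref{eq:can} and an integration by parts in $y$ therefore give
\begin{equation}\label{eq:d1}
\tfrac d{dt}(\cA\Xi_{N-j},\Xi_N)_\sS=(\cA^\sharp\Xi_{N-j},\Xi_N)_\sS+a([\cA,A]\Xi_{N-j+1},\Xi_N)_\sS+O(\delta\cD^2).
\end{equation}
Here the dissipation contributes $-2\mu(\cA\cC\nabla_t\p_y^{N-j}w,\nabla_t\Xi_N)_\sS$ up to commutators covered by Lemma \ref{lem:op}(i). This is $O(\cD^2/t)$ by Lemma \ref{lem:op}(ii), and $1/t\le\delta$.

Let $\pi_3$ be the cubic Taylor polynomial of $s^{-1/2}$ at $s=1$, and set
\[
\Sigma=A\,\pi_3(A^2).
\]
This approximates the sign of $A$. It commutes with $A$ exactly, and $\Sigma_\circ=\sS$. So the first order terms contribute only $[\p_y,\Sigma A]$, and
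\begin{equation}\label{eq:d2}
\tfrac d{dt}(\Sigma\Xi_N,\Xi_N)_\sS=(\Sigma^\sharp\Xi_N,\Xi_N)_\sS-2\mu\|\nabla_t\p_y^Nw\|^2+O(\delta\cD^2).
\end{equation}

\textbf{Normal form.} Write $\equiv$ for equality up to an operator of norm $O(\delta/t)$. The operators $A^2-1$, $(A^2-1)^\sharp$ and $A-\Sigma$ vanish at $q=0$, so their norms are $O(\delta t^{-1/4})$. The polynomial $s\pi_3(s)^2-1$ is divisible by $(s-1)^4$. Hence
\[
\Sigma^2\equiv1,\qquad\Sigma\Sigma^\sharp+\Sigma^\sharp\Sigma=(\Sigma^2)^\sharp\equiv0 .
\]
Define
\[
\mathcal Y_0=\Sigma^\sharp,\qquad\mathcal Y_{l+1}=-\tfrac12[\mathcal Y_l\Sigma,A-\Sigma],\qquad\cN_1=\tfrac12\sum_{l=0}^3\mathcal Y_l\Sigma,\qquad\cN_2=\tfrac12\cN_1^\sharp\sS .
\]
All of these belong to $\mathfrak I$. By induction $\mathcal Y_l\Sigma+\Sigma\mathcal Y_l\equiv0$, which gives $\frac12[\mathcal Y_l\Sigma,A]\equiv\mathcal Y_l-\mathcal Y_{l+1}$. Since $\mathcal Y_4\equiv0$,
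\begin{equation}\label{eq:hom}
[\cN_1,A]\equiv\Sigma^\sharp .
\end{equation}
At $q=0$ we have $(\Sigma^\sharp)_\circ=\theta[\sS,\sR]$, and $\sS\sR=-\sR\sS$. Thus
\[
(\cN_1)_\circ=-\theta\sR,\qquad(\cN_1^\sharp)_\circ=-\p_t\theta\,\sR,\qquad([\cN_2,A]-\cN_1^\sharp)_\circ=0 .
\]
The symbol of $(\cN_2^\sharp)_\circ$ is bounded by
\[
C\big(|\p_t^2\theta|+|\theta\p_t\theta|\big)\lesssim k^2/\Lambda^2\lesssim\langle\eta\rangle^2/t^2 .
\]
Apply Lemma \ref{lem:op}(ii) to these operators composed with $\cC$. We obtain
\begin{equation}\label{eq:rest}
\|([\cN_2,A]-\cN_1^\sharp)\Xi_{N-1}\|+\|\cN_2^\sharp\Xi_{N-2}\|\lesssim\delta t^{-1}\|w\|_{(N)} .
\end{equation}
Finally set
\[
E_N=(\Sigma\Xi_N,\Xi_N)_\sS-a^{-1}(\cN_1\Xi_{N-1},\Xi_N)_\sS+a^{-2}(\cN_2\Xi_{N-2},\Xi_N)_\sS .
\]
Lemma \ref{lem:op} gives the size of $E_N$. The differential inequality follows from \eqref{eq:d1}--\eqref{eq:rest}.
\end{proof}

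\begin{proof}[Proof of Proposition \ref{pro:energy}]
Let
\[
E=\cE[w]+\sum_{i=1}^N\cE[\Gamma^{i,N-i}w]+E_N .
\]
By interpolation $E\approx\|w\|_{(N)}^2$, and the corresponding dissipation is comparable to $\mu\|\nabla_tw\|^2_{(N)}$. For $W=\Gamma^{i,N-i}w$ with $i\ge1$, \eqref{eq:damp} gives $t\|W^y\|\le\|W\|+t^{-3}\|w\|_{(N)}$. It also gives
\begin{equation}\label{eq:wy}
\|\p_yw^y\|\lesssim t^{-1}\|w\|_{(N)},\qquad t\|w^y\|\le\|w\|+Ct^{-1}\|w\|_{(N)} .
\end{equation}
Now sum \eqref{eq:basic} and Lemma \ref{lem:top}, and absorb the dissipative part of $\delta\cD^2$. This yields $\frac d{dt}E\le(2+C\delta)E/t$, which proves the bound on $\|w\|_{(N)}$.

For the differences, \eqref{eq:damp} gives $t\|W_s^y\|\le\|W_s\|+|s|\|\p_yw^y\|$. By \eqref{eq:basic} and \eqref{eq:wy},
\[
\tfrac d{dt}\cE[W_s]^{1/2}\le\frac{1+C\delta}t\,\cE[W_s]^{1/2}+C|s|\eps_0t^{-19/20}.
\]
Integrate, divide by $|s|$, and let $s\to0$.
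\end{proof}

\subsection{Pressure Estimates}
By \eqref{eq:GN2} applied to $\Gamma w$ with $n=12$, and since $\frac1{11}(\frac32+\frac{21}{20})<\frac14$,
\[
\|\p_y^jw\|_\infty\lesssim\omega t^{(j-1)/4},\qquad1\le j\le11 .
\]
Introduce the algebra norms $\nn f_n=\max_{j\le n}t^{-j/4}\|\p_y^jf\|_\infty$. Then
\[
\nn w_{11}\lesssim\omega t^{3/4},\qquad\nn{\p_yw}_{10}\lesssim\omega,\qquad\nn{f_0(q)}_{11}\lesssim\omega t^{-1/4}.
\]
For $\dive_t$-free $h$, one or two applications of \eqref{eq:damp} give
\begin{equation}\label{eq:damp2}
\nn{h^y}_n\lesssim t^{-3/4}\nn h_{n+1},\qquad\nn{h^y}_n\lesssim t^{-1}\nn h_{n+2}.
\end{equation}
In particular
\begin{equation}\label{eq:wyinf}
\nn{w^y}_9\lesssim\omega t^{-1/4},\qquad\nn{\p_yw^y}_8\lesssim\omega t^{-1}.
\end{equation}

\begin{lemma}\label{lem:P}
We have $\|\nabla_tP\|_\infty\lesssim\omega t^{-1}$ and $\|(B\cdot\nabla)\p_XP\|_\infty\lesssim\omega t^{-3/2}$.
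\end{lemma}

\begin{proof}
The formula \eqref{eq:press} for $r$, together with $e^y=-\beta^y/(at)$ and \eqref{eq:wyinf}, gives
\[
\nn r_9\lesssim\omega t^{-1/4},\qquad\nn{r^y}_8\lesssim\omega t^{-5/4}.
\]
Let $p_n=\nn{\nabla_tP}_n$. Apply \eqref{eq:damp2} to $\nabla_t^\perp P$ and to $h=M^{-1}\nabla_tP+r$. For $n\le8$ we get
\[
\nn{\p_xP}_n\lesssim t^{-3/4}p_{n+1},\qquad\nn{h^y}_n\lesssim t^{-3/4}p_{n+1}+\omega t^{-1}.
\]
Since $M^{-1}=1+f_0(q)$, we can solve for $\p_y^tP$ in terms of $h^y$, $r^y$ and $\p_xP$. Therefore
\[
p_n\lesssim t^{-3/4}p_{n+1}+\omega t^{-1}.
\]
By \eqref{eq:GN1}, \eqref{eq:pressN} and Proposition \ref{pro:energy}, $p_9\lesssim\omega t^{51/20}$. Five iterations give $p_4\lesssim\omega t^{-1}$, and then $\nn{\p_xP}_1\lesssim\omega t^{-7/4}$. Finally,
\[
\p_XP=\p_xP-J^{-1}\p_xg\,\p_y^tP,\qquad\nn{\p_xg}_1\lesssim\omega t^{-5/4},\qquad B\cdot\nabla=\tfrac aJ\p_y ,
\]
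which gives the second bound.
\end{proof}

\subsection{Second Derivatives}
\begin{lemma}\label{lem:second}
We have $\mu\|\nabla_t^2w\|_\infty+\mu\|\nabla^2z\|_\infty\lesssim\omega t^{-1/5}$.
\end{lemma}

\begin{proof}
We have $\nabla^2z=f(q)\nabla_t^2w+f(q)\nabla_tq\nabla_tw$, so by \eqref{eq:coef} it suffices to treat $w$. By \eqref{eq:init} we may assume $t\ge2t_0$, and of course $\mu>0$. Let $w^\pm=u\pm\beta$. By \eqref{eq:sys}, \eqref{eq:coef} and Lemma \ref{lem:P},
\[
\|(T\mp a\p_y-\mu\Delta_t)w^\pm\|_\infty\lesssim\omega t^{-1/4}.
\]
The drift $d$ need not be small, so we follow it. Fix $(t,x_0,y_0)$. For $s\in[t/2,t]$ let $y_*(s)$ solve
\[
\dot y_*=d_*(s):=d(s,x_0,y_*),\qquad y_*(t)=y_0 .
\]
By \eqref{eq:coef}, $|d-d_*|\lesssim\omega t^{-1/4}\varpi$, where $\varpi=1+|y-y_*(s)|/t$. Hence
\[
\big(\p_s+(d_*(s)\mp a)\p_y-\mu\Delta_s\big)w^\pm=h,\qquad|h|\lesssim\omega t^{-1/4}\varpi,\qquad|\nabla_t^2h|\lesssim\omega t^C\varpi .
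\]
The last, crude, bound follows from \eqref{eq:GN1}, \eqref{eq:pressN} and Proposition \ref{pro:energy}.

The propagator $S(t,s)$ of the left-hand side is convolution with a Gaussian probability density on $\R^2$. Evaluated at $(x_0,y_0)$, this Gaussian is centred at height $y_*(s)\pm a(t-s)$ and has vertical variance $2\mu(t-s)\leq t$. Its covariance is the quadratic form
\[
2\mu\int_s^t\Lambda^2(\tau)\,d\tau\ \ge\ \tfrac12\mu(t-s)\Lambda^2(t).
\]
So each derivative $\nabla_t$ falling on the density costs $(\mu(t-s))^{-1/2}$, and the weight $\varpi$ costs a constant. Putting the derivatives either on the density or on $h$, we get
\[
\mu|\nabla_t^2S(t,s)h(s)|(x_0,y_0)\lesssim\omega\min\big(t^{-1/4}(t-s)^{-1},\ t^C\big).
\]
Duhamel's formula on $[t/2,t]$ now gives
\[
\mu|\nabla_t^2w^\pm|(t,x_0,y_0)\lesssim t^{-1}\|w(t/2)\|_\infty+\omega t^{-1/4}\ln t\lesssim\omega t^{-1/5}.\qedhere
\]
\end{proof}

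\subsection{The Maximum Principle}\label{sec:max}
\begin{lemma}\label{lem:G}
We have $\|G^\pm\|_\infty\lesssim\eps_0+\omega t_0^{-1/5}$.
\end{lemma}

\begin{proof}
We use the variables $(X,Y)$. Let $\cL=\p_t+Z^\mp\cdot\nabla-\mu\Delta$, and abbreviate $Z=Z^{\pm,x}$ and $G=G^\pm$. Since $\nu=\kappa$, we have $\cL Z=-\p_XP$ and $\cL B=(B\cdot\nabla)Z^\mp$. Therefore
\[
\cL G=-(B\cdot\nabla)\p_XP-2\mu\sum_i\p_iB\cdot\nabla\p_iZ .
\]
Decompose $\p_iB=\ell_iB+\chi_ie_2$. By \eqref{eq:dict},
\[
\ell=\nabla\ln B^x=-\nabla\ln J,\qquad\chi=B^x\nabla\frac{B^y}{B^x}=\frac aJ\nabla(\p_yg).
\]
Thus $|\ell|\lesssim|\nabla_tq|$ and $|\chi|\lesssim|\p_y\beta|/t\lesssim\omega/t$. Moreover
\[
(B\cdot\nabla)\p_iZ=\p_iG-\ell_i(a+G)-\chi_i\p_YZ .
\]
Inserting this, we obtain
\[
(\cL+2\mu\,\ell\cdot\nabla)G=-(B\cdot\nabla)\p_XP+2\mu|\ell|^2(a+G)+2\mu(\ell\cdot\chi)\p_YZ-2\mu\,\chi\cdot\nabla\p_YZ .
\]
Here $|G|\lesssim\omega$ by \eqref{eq:G} and \eqref{eq:boot}, and $|\p_YZ|\lesssim1+t|\nabla_tq|$. By \eqref{eq:coef} and Lemmas \ref{lem:P} and \ref{lem:second}, the right-hand side is $O(\omega t^{-6/5})$. The maximum principle and \eqref{eq:init} give the claim. If $\mu=0$, we integrate along characteristics instead.
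\end{proof}

\begin{proof}[Proof of Proposition \ref{pro:point}]
The last two terms of $\cK$ are bounded in Lemmas \ref{lem:P} and \ref{lem:second}, and $\p_yw^y$ in \eqref{eq:wyinf}. By \eqref{eq:dict},
\[
\p_y\beta^x=J^2\p_yb^x,\qquad\p_yu^x=J\p_yv^x-\sigma\p_y\beta^x .
\]
So \eqref{eq:G}, \eqref{eq:coef} and Lemma \ref{lem:G} give $\|\p_yw^x\|_\infty\lesssim\eps_0+\omega t_0^{-1/5}$. By \eqref{eq:GN1} and Proposition \ref{pro:energy},
\[
\|t^{-3}\p_xw\|_\infty\lesssim t^{3/2}\|t^{-3}\p_xw\|^{11/12}\|w\|_{(N)}^{1/12}\lesssim\eps_0t^{-1/5}.
\]
Finally, one-dimensional interpolation in $y$ and then in $x$ gives
\[
\|w\|_\infty^3\lesssim\|\p_yw\|_\infty\sup_x\|w(x,\cdot)\|_{L^2_y}^2\lesssim\|\p_yw\|_\infty\|w\|\big(\|w\|+\|\p_xw\|\big)\lesssim\omega^3t^{21/10}.
\]
Hence $t^{-3/4}\|w\|_\infty\lesssim\omega t^{-1/20}$.
\end{proof}

\section{The MHD Threshold}\label{sec:thres}
In this section we deduce Theorem \ref{thm:thres}. Now $t_0$ is fixed and constants may depend on it. For $t\le2t_0$ all estimates follow from \eqref{eq:local}. The $L^\infty$ bounds in \eqref{eq:A} and \eqref{eq:B} follow from Theorem \ref{thm:main}, \eqref{eq:dict} and \eqref{eq:coef}.

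For the $L^2$ bound, the energy identity for $z$ gives
\[
\tfrac12\tfrac d{dt}\|z\|^2\le\int|v^xv^y|+|b^xb^y|\ dX\,dY .
\]
By \eqref{eq:dict} we have $\|w\|=(1+O(t^{-1/4}))\|z\|$ and $\|z^y\|\le(1+Ct^{-1/4})\|w^y\|$. So \eqref{eq:wy} yields
\[
\tfrac d{dt}\|z\|\le(t^{-1}+Ct^{-5/4})\|z\|+C\eps t^{-19/20}.
\]
Therefore $\|z\|\approx\|w\|\lesssim\eps t$. It remains to prove \eqref{eq:C}.

\subsection{Decay up to a Polynomial Tail}
Here $w_{\neq}$ refers to the average in $x$ at fixed $y$. Averages of $z$, $\phi$, $B$ and $P$ are taken in $X$ at fixed $Y$.

\begin{lemma}\label{lem:tail}
For $t\ge2t_0$,
\[
\|w_{\neq}\|+t\|w^y\|\lesssim\eps te^{-c\mu t^3}+\eps t^{-10}.
\]
Moreover $\|z_{\neq}\|_{L^p}\lesssim\|w_{\neq}\|_{L^p}$ for $p\in\{2,\infty\}$.
\end{lemma}

\begin{proof}
The difference $W=W_s$ has no mode $k=0$. By Theorem \ref{thm:main}, its part with $|\eta|\ge|k|t/2$ has norm $O(\eps t^{-23/2})$. On the remaining frequencies $\Lambda\ge|k|t/2$. Hence
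\[
\|W^y\|\lesssim t^{-1}\|W\|+\eps t^{-23/2},\qquad\|W\|\lesssim t^{-1}\|\nabla_tW\|+\eps t^{-23/2}.
\]
Then \eqref{eq:basic} gives
\[
\tfrac d{dt}\cE[W]\le(C/t-c\mu t^2)\cE[W]+C\eps^2t^{-21}.
\]
Integrate over $[t/2,t]$ and use $\|w(t/2)\|\lesssim\eps t$. The average of $\|W_s\|^2$ over $s\in\T$ is $2\|w_{\neq}\|^2$, and the same holds for the vertical components. This proves the first claim.

Let $\bar z(y)$ be the average of $z$ in $x$. Since $z=atf_0(q)$, we have $\|z-\bar z(y)\|_{L^p}\lesssim\|w_{\neq}\|_{L^p}$ and $|\bar z'|\lesssim1$. Thus $\bar z(y)$ differs from $\bar z(Y-\phi_=(Y)/(at))$ by $O(|\phi_{\neq}|)$. Also $\|\phi_{\neq}\|_{L^p}\lesssim\|b^y\|_{L^p}\lesssim\|w_{\neq}\|_{L^p}$. So $z$ is within $C\|w_{\neq}\|_{L^p}$ of a function of $Y$ alone, which proves the second claim.
\end{proof}

Let $t_1\ge2t_0$ be a large constant, chosen below. Let $t_2$ be the first time $t\ge t_1$ with $\mu^{1/3}t\ge\ln t$, and $t_2=\infty$ if $\mu=0$. For $t\le t_2$ we have $t^{-10}\le C(t_1)e^{-\mu^{1/3}t}$, so Lemma \ref{lem:tail} gives \eqref{eq:C}.

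For $t\ge t_2$ we have $\mu t^3\ge(\ln t)^3$, and therefore $\|w_{\neq}\|\lesssim\eps t^{-10}$. Then \eqref{eq:GN1} with $i=1$, $n=13$ gives $\|\p_xw\|_\infty\lesssim\eps t^{-3}$. Consequently
\begin{equation}\label{eq:late}
\|z_{\neq}\|_\infty\lesssim\eps\mu,\qquad\|\nabla z\|_\infty+\mu\|\nabla^2z\|_\infty\lesssim\eps\qquad(t\ge t_2),
\end{equation}
with constants independent of $t_1$.

\subsection{Exponential Decay}
\begin{lemma}\label{lem:exp}
If $t_1$ is large and $\eps$ is small, then for $t\ge t_2$,
\[
\|z_{\neq}(t)\|\lesssim e^{-c\mu^{1/3}(t-t_2)}\|z_{\neq}(t_2)\| .
\]
\end{lemma}

\begin{proof}
We use the variables $(X,Y)$. Put $n^\pm=z^\pm_{\neq}$, $\zeta^\pm=z^{\pm,x}_=$, $s^\pm=1+\p_Y\zeta^\pm$, and
\[
\cL_\mp=\p_t+(Y\mp at+\zeta^\mp)\p_X\mp a\p_Y-\mu\Delta .
\]
From \eqref{MHD}, \eqref{eq:Phi} and $B\cdot\nabla\Phi=0$ we get
\begin{align*}
\cL_\mp n^\pm+s^\pm n^{\mp,y}e_1+\nabla P_{\neq}&=-(n^\mp\cdot\nabla n^\pm)_{\neq},\\
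\cL_\mp\phi_{\neq}&=B^x_=n^{\mp,y}-an^{\mp,x}-(n^\mp\cdot\nabla\phi_{\neq})_{\neq},\\
\cL_\mp\zeta^\pm&=-(n^\mp\cdot\nabla n^{\pm,x})_= .
\end{align*}
The divergence of the first equation and \eqref{eq:late} give $\|\nabla P_{\neq}\|\lesssim\|n\|$. The third equation and \eqref{eq:late} show that $\cL_\mp s^\pm$ and $\cL_\mp B^x_=$ are bounded. So are $s^\pm$, $\mu\p_Ys^\pm$ and $\p_YB^x_=$. Since $B^x_=\approx t$, the functions $\varrho^\pm=s^\pm/B^x_=$ satisfy
\[
|\varrho^\pm|+\mu|\p_Y\varrho^\pm|+|\cL_\mp\varrho^\pm|\lesssim t^{-1}.
\]
Define the adapted unknowns $\tilde n^\pm=n^\pm+\varrho^\pm\phi_{\neq}e_1$. As $\|\phi_{\neq}\|_{H^1}\lesssim\|n\|$, we have $\|\tilde n-n\|\lesssim\|n\|/t$. The term $s^\pm n^{\mp,y}e_1$ cancels in their equation:
\begin{equation}\label{eq:nt}
\cL_\mp\tilde n^\pm+\nabla P_{\neq}=-\dive(n^\mp\otimes n^\pm)_{\neq}+O_{L^2}(\|n\|/t).
\end{equation}

Let $(k,\xi)$ be dual to $(X,Y)$, and let $\mathfrak m=\pi+\arctan(\mu^{1/3}\xi/k)$ for $k\neq0$. We test \eqref{eq:nt} with $2\mathfrak m\tilde n^\pm$. The term $Y\p_X$ and the dissipation produce the symbol
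\[
\frac{\mu^{1/3}}{1+\mu^{2/3}\xi^2/k^2}+2\mu\mathfrak m(k^2+\xi^2)\gtrsim\mu^{1/3}+\mu(k^2+\xi^2).
\]
The term $\zeta^\mp\p_X$ produces the commutator $[\mathfrak m,\zeta^\mp]\p_X$. For fixed $k$, the convolution kernel $\mathfrak k$ of $\mathfrak m$ satisfies $|Y\mathfrak k(Y)|=\frac12\exp(-|kY|\mu^{-1/3})$. By Schur's test, the commutator has norm at most $\mu^{1/3}\|\p_Y\zeta^\mp\|_\infty\lesssim\eps\mu^{1/3}$.

Since $\mathfrak mn^\pm$ is divergence free, the pressure contributes $O(\|n\|^2/t)$. By \eqref{eq:late}, the quadratic term contributes $O(\eps\mu\|\nabla\tilde n\|^2)$, which is absorbed. Altogether
\[
\frac d{dt}\sum_\pm\langle\mathfrak m\tilde n^\pm,\tilde n^\pm\rangle\le\big(-c\mu^{1/3}+C\eps\mu^{1/3}+Ct^{-1}\big)\|\tilde n\|^2 .
\]
For $t\ge t_2$ we have $t^{-1}\le\mu^{1/3}/\ln t_1$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:thres}]
We have $\|z_{\neq}(t_2)\|\lesssim\eps t_2^{-10}\lesssim\eps e^{-\mu^{1/3}t_2}$, and $z^y=z^y_{\neq}$. So Lemma \ref{lem:exp} gives \eqref{eq:C} for $t\ge t_2$. This proves \eqref{eq:A}--\eqref{eq:C} for Schwartz data.

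General data are approximated in $H^{13}$ by divergence free Schwartz data. By \eqref{eq:local} and $\|\nabla z\|_\infty\lesssim\eps\langle t\rangle^4$, the solutions are bounded in $H^{13}$ on compact time intervals. They converge there in $L^2$, hence in $H^{12}$, and the estimates pass to the limit. Higher regularity persists by \eqref{eq:local}, and uniqueness is part of the local theory.

Finally, let $\mu>0$. The averages satisfy
\[
(\p_t\mp a\p_Y-\mu\p_Y^2)\zeta^\pm=-\p_Y(z^{\mp,y}z^{\pm,x})_= .
\]
By \eqref{eq:A} and \eqref{eq:C}, the product on the right decays exponentially in $L^2$. Duhamel's formula for the heat equation then gives $\|\zeta^\pm(t)\|\to0$, and with \eqref{eq:C} we conclude that $\|z(t)\|\to0$.
\end{proof}

\end{document}
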